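\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Vol}{Vol}
\begin{document}
\title[Critical metrics]{One curvature functional with critical metrics on all closed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
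\begin{abstract}
We show that there is an absolute constant $t_0$ such that, for each $t\ge t_0$, the volume-normalized functional $\int|Ric|^2+t\int R^2$ has infinitely many critical metrics on every closed three-manifold, orientable or not. The functional does not depend on the manifold, so its Euler--Lagrange equation has no topological obstruction. The metrics are obtained by closing the cusp of a hyperbolic knot complement along the meridian. The knots are chosen so that the geometry near the cusp is universally bounded, while the topology of the manifold lies arbitrarily far away.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In dimension three the critical points of the normalized Einstein--Hilbert functional have constant sectional curvature, and most closed manifolds carry none. Functionals quadratic in the curvature, studied since Berger \cite{Ber}, offer a wider class of distinguished metrics. In dimension four, Gursky and Viaclovsky \cite{GV} found critical metrics of $\int|W|^2+t\int R^2$ on several connected sums of Einstein manifolds, with $t$ adjusted to the summands. This raises a basic question: can one fixed functional have critical points on \emph{every} closed manifold of a given dimension? We answer it affirmatively in dimension three.

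Up to a factor, a normalized quadratic functional in this dimension is either $\Vol^{1/3}\int R^2$ or
\begin{equation}
\cF_t[g]=\Vol(g)^{1/3}\int_M\big(|Ric|^2+tR^2\big)\,dV .
\end{equation}
Anderson showed that the critical metrics of the first are Einstein or scalar-flat \cite{An97}. He used $\cF_t$ with $t$ large as a regularization of it, and constructed minimizers \cite{An97,An01}. In general these live only on an open, possibly empty, subset of $M$. Locally homogeneous critical metrics are found in \cite{La,BCG}, and rigidity theorems in \cite{GV01,GV15,Ca,CMM}. Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $t_0$ with the following property. For every $t\ge t_0$, every closed connected three-manifold carries a sequence of smooth critical metrics $g_n$ of $\cF_t$, of nonconstant scalar curvature, with $\cF_t[g_n]\to\infty$.
\end{theorem}

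\subsection{Admissible knots}
Let $K\subset M$ be a knot with a solid torus neighborhood, such that $N=M\setminus K$ has a complete hyperbolic metric $g_N$ of finite volume. Let $\cC\subset N$ be the cusp neighborhood on whose boundary the meridian has length $1/2$. It is always embedded. Its lattice is similar to $\ZZ+\omega\ZZ$, where $1$ is the meridian. We call $K$ \emph{$(k_0,c_0;c_1,d)$-admissible} if
\begin{itemize}
\item[(a)] $c_0\le\im\omega\le c_0^{-1}$, and $\operatorname{dist}(k\re\omega,\ZZ)\ge c_0$ for $1\le k\le k_0$;
\item[(b)] on $N\setminus\cC$ the injectivity radius is at least $c_1$, and it is at least $c_0$ within distance $d$ of $\cC$.
\end{itemize}
Theorem \ref{main} follows from the next two results, in which the order of the quantifiers is essential.

\begin{theorem}\label{knots}
For every $k_0$ there is $c_0>0$ such that the following holds. For every closed connected three-manifold $M$ there is $c_1>0$ such that, for every $d$, $M$ contains $(k_0,c_0;c_1,d)$-admissible knots whose complements have arbitrarily large volume.
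\end{theorem}

\begin{theorem}\label{fill}
There is an integer $k_0$, and for each $c_0>0$ a number $t_0$, such that the following holds. Given $t\ge t_0$ and $c_1>0$, there is $d$ such that every $(k_0,c_0;c_1,d)$-admissible knot $K\subset M$ gives a smooth critical metric $g$ of $\cF_t$ on $M$. It has nonconstant scalar curvature, and $\cF_t[g]\ge\Vol(N\setminus\cC)^{4/3}$.
\end{theorem}

\subsection{The gluing procedure}
Put $P=-R/2$ and $\ep=(4t+4/3)^{-1}$, and let $E$ be the traceless Ricci tensor. We look for critical points of
\begin{equation}
F[g]=\int_M\big(P^2+\ep|E|^2+3\big)dV=\ep\int_M\big(|Ric|^2+tR^2\big)dV+3\Vol(g).
\end{equation}
These are critical for $\cF_t$. Since the meridian is short, the cusp cannot be closed by a hyperbolic tube. We use two other torus-invariant solutions. The \emph{wall} solves the equation with $\ep=0$, and joins the cusp to a singularity modeled on the Kasner metric
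\begin{equation}\label{kasner}
d\rho^2+\rho^{-6/13}d\alpha^2+\rho^{24/13}dy^2 .
\end{equation}
The \emph{core} is a scalar-flat metric on a solid torus, asymptotic to \eqref{kasner}. The meridian \emph{grows} toward the singularity, and this allows it to close smoothly. Modulo diffeomorphisms, the Hessian of the glued metric has one negative direction, and one almost null direction which twists the core. The latter is handled by a Lyapunov--Schmidt reduction. The part of $N$ that depends on $M$ is controlled by exponential decay.

\subsection{Remarks}
The scheme follows the Dehn filling of Einstein metrics along long slopes \cite{An06,Ba} and the reduction in \cite{GV}. The equations of the core were derived as blow-up limits by Anderson \cite{An01}. His nonexistence result \cite[Theorem 0.2]{An01} assumes a bounded potential, and ours is unbounded. Lemma \ref{wallstab} uses the Einstein frame of $R^2$ gravity \cite{Wh}. Theorem \ref{knots} combines work of Myers \cite{My}, Adams \cite{Ad} and Thurston \cite{Th}; compare the models in \cite{BMNS}.

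The constant $t_0$ is not explicit. The method does not reach $\int|Ric|^2$ or $\int|Rm|^2$, and it does not settle the question in dimension four.

\section{The building blocks}
\subsection{Torus-invariant metrics}
Consider
\begin{equation}\label{ansatz}
g=e^{-2v}du^2+e^{2u}\big(e^{2w}(d\alpha+\chi\,dy)^2+e^{-2w}dy^2\big),
\end{equation}
where $v,w,\chi$ are functions of $u$. Primes denote $d/du$. Put
\[
x=(w',\tfrac12e^{2w}\chi'),\qquad Dx=(x_1'-2x_2^2,\ x_2'+2x_1x_2),\qquad Y=e^{2u+3v}.
\]
The level sets of $u$ have principal curvatures $e^v(1\pm|x|)$. The Riccati and Gauss equations give
\begin{align*}
\sigma&:=e^{-2v}P=2v'+3+|x|^2,\\
\cE&:=e^{-4v}|E|^2=2\big|Dx+\tfrac12(1+\sigma-|x|^2)x\big|^2+\tfrac16(\sigma-3+3|x|^2)^2 .
\end{align*}
Thus $F$ has density $Y(\sigma^2+\ep\cE)+3e^{2u-v}$.

When $\chi=0$ we write $x$ for $x_1$. Regard $\cE$ as a function of $(x,x',\sigma)$, and set
\begin{equation}\label{AB}
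\begin{split}
p&=Y(2\sigma+\ep\cE_\sigma),\\
\cA&=2px+\ep\big(Y\cE_x-(Y\cE_{x'})'\big)+\tfrac{15}8,\\
\cB&=3Y(\sigma^2+\ep\cE)-3e^{2u-v}-2p'.
\end{split}
\end{equation}
The first variation is $\int(\cB\,\delta v-\cA'\delta w)du$. The gradient of $F$ is diagonal and divergence-free. So where $x$ and $v'$ are bounded,
\begin{equation}\label{grad}
|\nabla F|\le Ce^{v-2u}(|\cA'|+|\cB|+|\cB'|).
\end{equation}
Put $a=\delta v$, $b=\delta w'$, $z=\frac12e^{2w}\delta\chi'$ and $q=2a'+2xb$. Half the second variation in $(v,w,\chi)$ is $\int(\cQ+\cT)du$, where
\begin{equation}\label{Q}
\begin{split}
\cQ={}&Yq^2+6Y\sigma aq+\big(\tfrac92Y\sigma^2+\tfrac32e^{2u-v}\big)a^2+pb^2\\
&+\ep Y\big(\tfrac92\cE a^2+3a\cE^{(1)}+\cE^{(2)}\big),\\
\cT={}&pz^2+\ep Y\cE^{\perp}.
\end{split}
\end{equation}
Here $\cE^{(j)}$ is the Taylor term of degree $j$ of $\cE$ with increment $(b,b',q)$, and $\cE^\perp$ is the term of degree two in $x_2=z$ at fixed $\sigma$.

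The subscript $K$ will denote the Kasner values
\[
x_K=-\tfrac53,\qquad v_K'=-\tfrac{26}9,\qquad p_K=2Y_K\sigma_K=\tfrac9{16}.
\]
All asymptotic expansions in this section may be differentiated.

\subsection{The wall}
\begin{proposition}\label{wall}
For $\ep=0$ the system $\cA=\cB=0$ has a solution $(v_w,x_w)$ on $\RR$ with $0<P<3$ and $P'>0$. As $u\to\infty$, $v_w$ and $x_w$ are $O(e^{-2u})$. As $u\to-\infty$, the quantities $v_w-v_K$, $x_w-x_K$ and $\sigma_w/\sigma_K-1$ are $O(e^{44u/9})$, for a suitable additive constant in $v_K$.
\end{proposition}
\begin{proof}
Consider the system
\[
P'=P\eta,\qquad 4\eta'=\nu\big(P^2-9-3\eta(P^2-1)\big),\qquad \nu'=\nu\big(4+\eta-\tfrac32\nu(P^2-1)\big).
\]
Given a solution with $P,\nu>0$, put $e^{-2v}=\nu P$, $\sigma=\nu P^2$ and $x^2=1+2\eta+\frac12\nu(3-P^2)$. Differentiation gives $\sigma=2v'+3+x^2$ and $p'/p=\frac34\nu(P^2-1)=-x'/x$. So $\cB=0$ and $px$ is constant.

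The equilibrium $(0,\frac89,0)$ has a two-dimensional unstable manifold, with exponents $\frac89$ and $\frac{44}9$. Its orbits with $P,\nu>0$ form an interval, and they enter the region $\{P<3,\ 0<\eta<1\}$, where $\eta'<0$. They can leave only transversally, through $\eta=0$ or through $P=3$, because the corner is invariant. The limiting orbit $P\equiv0$ leaves in the first way, and the limiting orbit $\nu\equiv0$ in the second. No orbit blows up in the region, since the $\eta$-equation bounds $\int\nu$ while $P\le1$.

Hence some orbit stays for all time. Along it $\eta\downarrow0$, and $\nu'>0$ whenever $\nu<1/3$. It follows that $P\uparrow3$ and $\nu\to1/3$. The stable exponents there are $-4$ and $-1-\sqrt{5/2}<-2$. Finally, take $x<0$ and translate $u$ so that $p(-\infty)=9/16$. Then $\cA=0$.
\end{proof}

\subsection{The core}
Impose $\sigma=0$, and put $s=-\log(\ep Y)$, $\zeta=e^s$ and $\kappa=5+3|x|^2$. Then $ds=\frac12\kappa\,du$. Dots denote $d/ds$, and $D_s=2\kappa^{-1}D$. Substitution gives
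\begin{multline}\label{corelag}
\big(\ep Y\cE+\tfrac{15}8x_1-\tfrac98v'-\tfrac18\big)du\\
=\big(e^{-s}(\kappa|D_sx|^2+G_0)+G_1\big)ds-d\big(\tfrac12e^{-s}(1-|x|^2)^2\big),
\end{multline}
where
\[
G_0=\frac{(1-|x|^2)^3}{2\kappa},\qquad G_1=\frac{25+30x_1+9|x|^2}{8\kappa}.
\]
For scalar $x$ we have $1-G_1=\frac{15}8(1-x)^2/\kappa$ and
\begin{equation}\label{force}
\kappa^2\,\partial_x(G_0+\zeta G_1)=\tfrac{15}4\zeta(5+3x)(1-x)-6x(1-x^2)^2(3+x^2).
\end{equation}

\begin{proposition}\label{core}
The functional
\[
J(x)=\int_\RR\big(e^{-s}(\kappa\dot x^2+G_0)+G_1-1_{s<0}\big)ds
\]
has a minimizer $x_c$ among functions $x:\RR\to[-2,1]$ with $x(-\infty)=1$. It satisfies:
\begin{itemize}
\item[(i)] $-2<x_c<1$; also $\zeta\ge4(1-x_c)^2$, and $\zeta\ge5(1-x_c)^2$ where $x_c\le-1$;
\item[(ii)] $\dot x_c<0$ wherever $x_c\ge-5/3$;
\item[(iii)] $x_c=-\frac53+O(e^{-s})$ as $s\to\infty$, and $x_c$ is smooth in $\zeta$ at $\zeta=0$.
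\end{itemize}
\end{proposition}
\begin{proof}
Put $\xi=\int_x^1\sqrt\kappa\ge\sqrt5(1-x)$ and $I=\int e^{-s}\dot\xi^2$, so that $\xi^2\le I\zeta$. Where $x\le-1$, Jensen's inequality gives $\xi^2\ge\frac{23}4(1-x)^2\ge23$. Only there is $G_0$ negative, and $G_0\ge-\frac45$. Hence
\[
\int e^{-s}G_0\ge-\tfrac4{115}I,\qquad\int_{-\infty}^0(1-G_1)\le\tfrac3{40}I .
\]
So $J$ is coercive and has a minimizer. As for any such obstacle problem, it is $C^{1,1}$.

The function $\cH=e^{-s}(\dot\xi^2-G_0)-G_1$ satisfies
\begin{equation}\label{ham}
\dot\cH=e^{-s}(\dot\xi^2+G_0),\qquad\cH(-\infty)=-1,\qquad\cH(\infty)=0 .
\end{equation}
Thus $I\le23/22$ and $\zeta\ge\frac{22}{23}\xi^2$. This gives the bounds on $\zeta$ in (i), and $\zeta\ge22$ where $x\le-1$. Also $\cH\le\frac45e^{-s}$. Where $x\le-1$ we have $G_1\le1/16$, and so $\dot\xi^2\le\zeta/16+4/5\le\zeta/10$. Therefore $\sqrt\zeta$ increases by at least $\sqrt{20}$ while $x$ passes from $-1$ to $-2$. At a contact with $-2$ we would have $\zeta>80$. Then \eqref{force} is negative, which contradicts the variational inequality. Contact with the equilibrium $x=1$ is excluded by uniqueness for the ODE.

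At critical points of $x$ we have $G_1=-\cH-e^{-s}G_0$, which tends to $0$ as $s\to\infty$. Since $G_1$ is integrable at $\infty$, it follows that $x\to-5/3$. Suppose $\dot x=0$ at a point with $x\ge-5/3$. If $x$ has already reached $-1$, then $\zeta\ge22$. Otherwise \eqref{ham} gives $\xi^2/\zeta\le1-G_1$, so $\zeta\ge13$. In both cases \eqref{force} is positive, and the point is a strict local minimum. Since $x\to-5/3$, it is followed by a local maximum above $-5/3$, a contradiction. This proves (ii).

Since $\partial_x^2G_1(-5/3)>0$, multiples of $e^{-s}$ are barriers at $+\infty$ for $x+5/3$, and inductively for its derivatives. At $-\infty$ we have $\ddot\xi-\dot\xi=O(e^{s/2})\xi$, so $\xi/\zeta$ is bounded. This quotient solves an equation $\zeta f_{\zeta\zeta}+2f_\zeta=\Phi(\zeta,f)$ with $\Phi$ smooth, and is therefore smooth in $\zeta$.
\end{proof}

Define $u$ by $du=2\,ds/\kappa$, and $v_c$ by $\ep Y_c=e^{-s}$. Translate $u$ so that $Y_c/Y_K\to1$. Then $s$ is bounded at
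\[
u_c=\tfrac3{20}\log\ep .
\]
With $\cE$ evaluated at $\sigma=0$, put
\[
Z(u)=\int_u^\infty e^{-s}\cE\,du,\qquad 2p_c=\tfrac98-3Z,\qquad \sigma_c=\tfrac\ep2(e^sp_c-\cE_\sigma).
\]
By \eqref{corelag} and \eqref{ham}, we have $Z(-\infty)=1$ and
\[
e^{-s}(\cE-x'\cE_{x'})+\tfrac1{16}(5+3x)^2=\tfrac12\kappa Z .
\]
Differentiating this identity gives
\begin{equation}\label{coreeq}
2p_cx+e^{-s}\cE_x-(e^{-s}\cE_{x'})'+\tfrac{15}8=0,\qquad 2p_c'=3e^{-s}\cE .
\end{equation}
These are the leading parts of $\cA=\cB=0$.

As $s\to\infty$, the quantities $v_c-v_K$, $x_c-x_K$ and $\sigma_c/\sigma_K-1$ are $O(e^{-s})$. At $\zeta=0$ the functions $u-s/4$, $v+s/2$, $w-s/4$ and $\sigma_c/(\ep\zeta)$ are smooth in $\zeta$. Hence the metric closes smoothly at $u=-\infty$, with radial coordinate $\sqrt\zeta$, if $\alpha$ has period
\begin{equation}\label{ell}
\ell=\pi\lim_{u\to-\infty}e^{-u-v-w}.
\end{equation}

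\begin{proposition}\label{corestab}
The second variation at $(x_c,0)$ of the right side of \eqref{corelag} is positive on every nonzero $\psi:\RR\to\RR^2$ with $\int e^{-s}|\dot\psi|^2+(1+e^{-s})|\psi|^2<\infty$.
\end{proposition}
The proof is given in Appendix \ref{app}.

\section{The approximate metric}
Fix an admissible knot. From now on $c$ and $C$ depend only on $c_0$, and $\ep$ is small in terms of $c_0$ only. Let $\vartheta$ be a smooth step function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
\[
x=x_c+\vartheta(u-u_c)(x_w-x_K),\qquad\sigma=\sigma_c\big(1+\vartheta(u-u_c)(\sigma_w/\sigma_K-1)\big).
\]
Solve $2v'=\sigma-3-x^2$ and $w'=x$ with $v(\infty)=w(\infty)=0$, and define $\ell$ by \eqref{ell}. Since $1+x_K+v_K'=-32/9$,
\[
\ell\asymp\ep^{8/15}=\ep^{1/2+1/30}.
\]
Put $\gamma=10^{-3}$ and $\tau_0=\ell\ep^{-2\gamma}$. For $|\tau|\le\tau_0$ take $\chi=\tau(1-\vartheta(u))$ in \eqref{ansatz}, and divide the $(\alpha+iy)$-plane by $\ell(\ZZ+\omega\ZZ)$. The result is a smooth metric on a solid torus. Near $u_1=-\log2\ell$ it agrees up to $O(\ell^2)$ with $g_N$ near $\partial\cC$. Interpolating on $u_1-1\le u\le u_1$, we obtain a metric $g_\tau$ on $M$.

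We use the measure $d\mu=dV/(\ell^2\im\omega)$, and divide $F$ by the same constant. Let $\bar u$ be a smoothing of $\max(u_c,\min(u,0))$, extended by $0$, and put
\[
r=e^{26\bar u/9},\qquad W=e^{-44\bar u/9},\qquad\widetilde W=We^{20\gamma\bar u/3}.
\]
Then $c\ep^\gamma W\le\widetilde W\le CW$. The measure $W\,d\mu$ projects to a measure comparable to $\min(1,e^{4(u-u_c)})\max(1,e^{2u})\,du$. With absolute constants,
\begin{equation}\label{geom}
\begin{gathered}
|\nabla^jRm|\le C_jr^{-2-j},\qquad c\ep\le Wr^4=e^{20\bar u/3}\le C,\\
|P|+r|\nabla P|\le CWr^2,\qquad P\ge cWr^2-C\ep r^{-2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{error}
At $g_\tau$ the gradient of $F$ is supported in $\{u\le u_1\}$, and
\[
\sup W^{-1}|\nabla F|+\Big(\int W^{-1}|\nabla F|^2d\mu\Big)^{1/2}\le C(\ell+|\tau|).
\]
\end{lemma}
\begin{proof}
The interpolation contributes $C\ell$, and the twist $C|\tau|$. For the rest we use \eqref{grad}.

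On $[u_c,0]$ put $d_w=e^{44u/9}$ and $d_c=\ep e^{-20u/3}$. Each of $v-v_K$, $x-x_K$ and $\sigma/\sigma_K-1$ is the sum of its wall value, its core value, and $O(d_wd_c)$. The terms of $\cA$ and $\cB$ are smooth functions of these quantities and their derivatives, with coefficients of size $1$, $O(d_w)$ or $O(d_c)$. The terms involving only the wall cancel by Proposition \ref{wall}, and those involving only the core cancel by \eqref{coreeq}. So $\cA$, $\cB$ and their derivatives are $O(d_wd_c)=O(\ep e^{-16u/9})$, which is at most $C\ep^{11/15}$.

For $u\ge0$ they are $O(\ep)$, since $\cE$ vanishes to second order at the hyperbolic metric. For $u\le u_c$ they are $\ep^{11/15}$ times smooth functions of $\zeta$, and $\cB$ vanishes at $\zeta=0$. These regions contribute $C\ep^{11/15}\le C\ell$.
\end{proof}

On the solid torus we split each tensor as $h=\bar h+h^\perp$, where $\bar h$ is the average over the torus action.

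\begin{lemma}\label{poinc}
On each orbit with $u\le u_1-L$ we have $\|h^\perp\|_{L^2}\le\theta r\|\nabla h^\perp\|_{L^2}$. Here $\theta=C_0/k_0+C\ep^{1/2}$ for $u\le0$, with $C_0$ absolute, and $\theta=C\ell e^u$ for $u\ge0$. The numbers $k_0$ and $L$ are assumed large.
\end{lemma}
\begin{proof}
For $u\le0$ absorb the twist into $\alpha$, which changes $\re\omega$ by $O(\tau)$. A character $(k,n)\ne(0,0)$ has frequencies $2\pi k/\ell$ in $\alpha$ and $2\pi(n-k\re\omega)/(\ell\im\omega)$ in $y$. By (a), either $|k|>k_0$, or the second frequency has size at least $c/\ell$. Now
\[
|\cL_Xh|\le(|X|/r+2|\nabla X|)(r|\nabla h|+|h|).
\]
The first factor is at most $C_0/\ell$ for $X=\partial_\alpha$, and at most $C\ep^{1/2}/\ell$ for $X=\partial_y$. For $u\ge0$ it is at most $Ce^u$ for both. Absorbing $|h|$ gives the result.
\end{proof}

\section{The nonlinear map}
Let $R'$ be the linearized scalar curvature at $g_\tau$. Define
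\[
\|h\|_*^2=\int\big((R'h)^2+W|h|^2+Wr^2|\nabla h|^2+\ep|\nabla^2h|^2\big)d\mu .
\]
The unmarked symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\widetilde Wd\mu)$.

Let $m=e^{\beta\varrho}$, where $\varrho\ge0$ is a smoothing of $\min(\operatorname{dist}(\cdot,\{u\le u_1\}),d-3)$ which has bounded derivatives and vanishes on the solid torus. Put
\[
\|h\|_\pm=\|m^{\pm1}h\|_* .
\]
We first choose $\beta>0$ so small, depending on $\ep$, that commutators with $m$ are negligible. We then choose $d$ so large that $e^{\beta d}$ dominates the constants below which depend on $\ep$ and $c_1$. This is the only place where $c_1$ enters.

\begin{proposition}\label{cubic}
We have $\sup|h|\le C\|h\|_+$. If $\|h\|_+\le\ep^{1/2}$, then
\[
|D^3F(g_\tau+h)(h_1,h_2,h_3)|\le C\ep^{-1/2}\|h_1\|_+\|h_2\|_+\|h_3\|_- .
\]
\end{proposition}
\begin{proof}
At distance more than $d-1$ from the solid torus, the unweighted estimates hold with constants depending on $\ep$ and $c_1$. The spare factor $m^{-1}$ absorbs these. On the rest of $M$ it suffices to prove the estimates for $\|\cdot\|_*$.

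By \eqref{geom}, for $\lambda\le Cr$ the value of $|h|^2$ is bounded by $C$ times the mean of $|h|^2+\lambda^2|\nabla h|^2+\lambda^4|\nabla^2h|^2$ over a $\lambda$-ball. For $u\le u_c$ take $\lambda=r$, and use $Wr^4\asymp\ep$. Outside the solid torus take $\lambda=1$, and use $\ell^2\le\ep$. In between take $\lambda=\ell e^{u+w}$, which is comparable to the diameter of the orbit. The first two means are then controlled by the one-dimensional Sobolev inequality in $u$ and by the gradient term of the norm. The third is at most
\[
C(\lambda/r)^3\,Wr^4\ep^{-1}\min(1,e^{-2u})\,\|h\|_*^2 .
\]
The coefficient is bounded, because $\lambda/r\asymp(\ep/Wr^4)^{8/15}$ for $u\le0$, and $\lambda\asymp\ell e^u$ for $u\ge0$.

Next we use $\|\nabla h\|_{L^4}^2\le C\sup|h|\,\|\nabla^2h\|_{L^2}$. It shows that for $j\ge2$ the $j$-th variation of the curvature at $g_\tau+h$ has $L^2$ norm at most $C\ep^{-1/2}\prod\|h_i\|_*$. In particular, the first variations of $R$ and of $\ep^{1/2}Rm$ at $g_\tau+h$ are bounded in $L^2$ by $C\|h_i\|_*$. This handles every term of $D^3F$ except those where $R(g_\tau)$, $\ep^{1/2}E(g_\tau)$ or a constant multiplies an expression trilinear in the $h_i$. In such a term some $h_i$ is undifferentiated. The multiplier is $O(W^{1/2})$, so Cauchy--Schwarz gives the same bound.
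\end{proof}

\section{The second variation}
Let $B=D^2F(g_\tau)$, and write $B(h)=B(h,h)$. Let $\delta h$ denote the divergence of a tensor $h$.

\subsection{Local estimates}
\begin{lemma}\label{garding}
With absolute constants, $|B(h)|\le C\|h\|_*^2$ and
\[
\|h\|_*^2\le CB(h)+C\int\big(W|h|^2+Wr^2|\delta h|^2+\ep|\nabla\delta h|^2\big)d\mu .
\]
At a hyperbolic metric, $B(h)\ge c\|h\|_{H^1}^2-C\|\delta h\|_{L^2}^2$ for compactly supported $h$.
\end{lemma}
\begin{proof}
After integration by parts, $B(h)$ is the integral of
\[
\tfrac12(R'h)^2+P\big(\tfrac12|\nabla h|^2+\tfrac12|\nabla\tr h|^2-|\delta h|^2-R'h\tr h\big)+2\ep|E'h|^2 ,
\]
up to terms $O\big(Wr|h||\nabla h|+W|h|^2+\ep r^{-2}(|h||\nabla^2h|+|\nabla h|^2)\big)$. The system $(E'h,R'h,\nabla\delta h)$ controls $\nabla^2h$ in $L^2$ up to lower order terms. The first claims follow from \eqref{geom}, from $P^2\le CW$, and by interpolating $\ep r^{-2}|\nabla h|^2$.

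At a hyperbolic metric write $P^2+3=(P-3)^2-3(R+2)$. Then $B(h)$ is the integral of $2\ep|E'h|^2$ plus
\[
\tfrac12(R'h)^2+3\big(\tfrac12|\nabla h|^2-|h|^2+(\tr h)^2-|\delta h|^2+\tfrac12\,\delta h\cdot\nabla\tr h-\tfrac12R'h\tr h\big).
\]
For the traceless part use $\int|\nabla h^\circ|^2\ge3\int|h^\circ|^2$, as in \cite{Ko}. The remaining form $\frac12(R'h)^2-\frac32R'h\tr h+2(\tr h)^2$ is positive definite.
\end{proof}

We now fix $k_0$ so large that, for tensors of zero average, Lemma \ref{poinc} absorbs the zeroth order terms in Lemma \ref{garding}. This includes those coming from the gauge condition $\delta(\widetilde Wh)=0$ imposed below.

\subsection{Invariant variations}
Let $\cQ_w$ be the form \eqref{Q} of the wall, with $\ep=0$.

\begin{lemma}\label{wallstab}
Suppose that $\int Y_wq^2+(1+e^{2u})b^2+e^{2u}a^2$ is finite and nonzero, and that $\int ae^{-u-v_w}du=0$. Then $\int\cQ_w>0$.
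\end{lemma}
\begin{proof}
We have $P^2\ge2e^\phi P-e^{2\phi}$, with equality for $\phi=\log P$. Put $\tilde u=u+\phi$ and $H=e^{v-\phi}(1+\phi')$. After integration by parts, the resulting lower bound for $F+\frac{15}8\int x\,du$ is
\[
\int\Big(2e^{2\tilde u}H(w_{\tilde u}^2+\phi_{\tilde u}^2-1)+e^{2\tilde u}H^{-1}(3e^{-3\phi}-e^{-\phi})+\tfrac{15}8w_{\tilde u}\Big)d\tilde u .
\]
The wall is a critical point of this functional. For a fixed function $H(\tilde u)$ it is convex, and strictly so in $\phi$, because $P^2<27$.

The variation of $H(\tilde u)$ vanishes if the variation of $\phi(\tilde u)$ is
\[
\varphi=-e^{u+v}\int_{-\infty}^uae^{-u-v}du .
\]
If $(a,b)$ has compact support and satisfies the constraint, then $\varphi$ has compact support. So $\int\cQ_w\ge\int\lambda\varphi^2$ for a fixed positive function $\lambda$. Such pairs are dense. Indeed $a=o(|u|^{1/2})$ at $-\infty$, so there we may replace $(a,b)$ by $(\psi a,\psi b-\psi'a/x)$ with a slowly varying cutoff $\psi$. Thus the inequality holds in general. If $\int\cQ_w\le0$, then $\varphi=0$. Hence $a=0$, and then $b=0$.
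\end{proof}

Let $\cQ_c$ consist of the terms $pb^2+\ep Y(\cdots)$ of \eqref{Q}, evaluated on the core with $\sigma=q=0$. For $a'=-x_cb$, its integral is half the second variation of \eqref{corelag}. The variation of $x$ at fixed $s$ is $b+3a\dot x_c$. By Proposition \ref{corestab}, this form is nonnegative, and its kernel is spanned by the translation
\[
(a_0,b_0)=(-\kappa/6,\ x_c').
\]
Differentiating \eqref{coreeq} in $u$ shows that, for arbitrary $(a,b)$,
\begin{equation}\label{zero}
2\int\cQ_c\big((a_0,b_0),(a,b)\big)=-\int p_c'\,(2a'+2x_cb),
\end{equation}
up to a term $O(e^{-s})(|a|+|b|)$ at an upper endpoint.

For a constant $U$, define
\begin{align*}
\Lambda(a)&=\int a\,\vartheta(U-|u|)\,e^{-u-v_w}du,\\
\cN&=\|a\|^2+\|\delta w\|^2+\int_0^\infty e^{2u}(a'^2+b^2+\ep b'^2)du .
\end{align*}

\begin{lemma}\label{inv}
For a sufficiently large fixed $U$, smooth variations of $g_0$ of the form \eqref{ansatz}, supported in $\{u<u_1-1\}$, satisfy
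\[
\int\cT\ge c\int\big((1+e^{2u}+\ep Y)z^2+\ep Yz'^2\big),\qquad \int\cQ\ge c\,\cN\ \text{ if }\Lambda(a)=0 .
\]
\end{lemma}
\begin{proof}
Split $\RR$ at $u_c/2$ into $I_1\ni0$ and $I_2\ni u_c$. Let $n_j(a,b)^2$ be the integral over $I_j$ of $Yq^2+(1+e^{2u}+\ep Y)b^2+\ep Yb'^2$, with $e^{2u}a^2$ added on $I_1$. Since $a'=q/2-xb$, these norms allow $a$ to grow at most like a square root on $[u_c,0]$.

\emph{The wall.} We have
\[
\int_{I_1}\cQ\ge\int_{I_1}(\cQ_w+\ep Yb'^2)-o(1)n_1^2 .
\]
Integrate the term $12Y\sigma aa'$ by parts for $u>0$. Then $\cQ_w$ becomes $Yq^2+pb^2+6e^{2u}a^2$ plus terms which contain a factor $a$ and whose tails are uniformly small for bounded $n_1$. The latter pass to weak limits.

Suppose the inequality $\int_{I_1}\cQ\ge c\,n_1^2$ failed along a sequence with $n_1=1$, $\Lambda(a)=0$, $\ep\to0$ and $U\to\infty$. By semicontinuity and Lemma \ref{wallstab}, the weak limit is zero. The positive terms then force $n_1\to0$, a contradiction.

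\emph{The core.} On $I_2$ write $(a,b)=(\tilde a,\tilde b)+\lambda(a_0,b_0)$ with $\tilde a(u_c)=0$, and let $n_2=n_2(\tilde a,\tilde b)$. Then $|\lambda|\le C|u_c|^{1/2}(n_1+n_2)$. On $I_2$ the coefficients agree with those of the core to relative order $\ep^{11/30}$. Moreover $\int_{I_2}(Y\sigma^2+e^{2u-v})\le C\ep^{11/30}$, and $Y\asymp e^{-s}/\ep$. Together with \eqref{zero}, this gives
\[
\int_{I_2}\cQ(a,b)=\int_{I_2}\big(Y\tilde q^2+\cQ_c(\tilde a,\tilde b)\big)+o(1)(n_1^2+n_2^2).
\]
The form $\cQ_c$ equals
\[
2e^{-s}\big(b'+\tfrac12(1-3x_c^2)b\big)^2+\big(6e^{-s}+\tfrac9{16}\big)b^2
\]
plus terms which pass to weak limits. A weak limit as $\ep\to0$ has $\tilde q=0$ and $\tilde a(u_c)=0$. So the same contradiction argument bounds the last integral below by $c\,n_2^2$.

Finally $|a|+|\delta w|\le C(1+|\bar u|)^{1/2}(n_1+n_2)$ for $u\le0$, and Hardy's inequality applies for $u\ge0$. Thus $\cN\le C(n_1^2+n_2^2)$.

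The argument for $\cT$ is the same. Here $p\ge c(1+e^{2u})$ dominates away from the core. The leading part at the axis is $2e^{-s}(z'+2z)^2$, and the limit form is positive by Proposition \ref{corestab}.
\end{proof}

\subsection{The global estimate}
An invariant tensor $k$ determines a variation $a$ of $v$, which vanishes when $k$ is a Lie derivative of $g_\tau$. Hence $\Lambda(a(\bar h))=\langle h,k_1\rangle$ for a smooth invariant tensor $k_1$ supported in $\{|u|\le U\}$. Let $k_2$ be a bump function on $[u_c,u_c+1]$ times the symmetric product of the unit covectors along $d\alpha+\tau dy$ and $dy$. Both $k_1$ and $k_2$ are orthogonal to all Lie derivatives of $g_\tau$. Put
\[
V=\{h\in H^2:\ \delta(\widetilde Wh)=0,\ \langle h,k_1\rangle=\langle h,k_2\rangle=0\}.
\]
For $h\in V$ the flux of $\widetilde W\bar h(X,\cdot)$ through each orbit vanishes, when $X=\partial_\alpha$ or $\partial_y$. So $\bar h$ has no $du\,d\alpha$ or $du\,dy$ components.

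Take cutoffs with $\psi_1^2+\psi_2^2=1$, with $\psi_1=1$ on the core, and with derivatives $O(1/L)$ supported in the band $A=\{u_1-2L\le u\le u_1-L\}$. Put $k=\psi_1\bar h$. If $4f$ is the trace of $k$ on the orbits, then
\begin{equation}\label{area}
k=k^*+\cL_{f\partial_u}g_\tau ,
\end{equation}
where $k^*$ is a variation of the form \eqref{ansatz}. Let $(a,b,z)$ be its data.

\begin{proposition}\label{coercive}
For $L$ large and then $\ep$ small, every $h\in V$ satisfies
\[
B(h)\ge c\ep^\gamma\|h\|_*^2,\qquad\tfrac12B(h)\ge(1-C/L)\int\cT(z).
\]
\end{proposition}
\begin{proof}
We may assume that $h$ is smooth. By localization and torus invariance,
\[
B(h)=B(k)+B(\psi_1h^\perp)+B(\psi_2h)+O(L^{-1})\|h\|^2_{H^1(A)}.
\]
Here the terms with exactly one derivative on the cutoffs cancel, and the others are reduced to $H^1$ by integration by parts.

Reparametrize $g_\tau+\lambda k$ in the form \eqref{ansatz} and differentiate twice in $\lambda$. This gives
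\[
\tfrac12B(k)=\int(\cQ+\cT)+O(\tau_0)\Big(\cN+\int\cT\Big)+DF(k''),
\]
where $|k''|\le C(|k|^2+r^2|\nabla k|^2+r^2|k||\nabla^2k|)$. By Lemma \ref{error} the last term is $O(\tau_0\ep^{-1/2})\|h\|_*^2$. On the support of $\psi_2$ the metric is within $C_L\ell^2$ of $g_N$, and $\ell^2\le C\ep^{16/15}$. Put
\[
\cP=\cN+\|\psi_1h^\perp\|_*^2+\|\psi_2h\|_{H^1}^2 .
\]
Lemmas \ref{poinc}, \ref{garding} and \ref{inv} now give
\begin{equation}\label{ims}
\tfrac12B(h)\ge(1-C\tau_0)\int\cT+c\,\cP-CL^{-1}\|h\|^2_{H^1(A)}-\ep^{1/40}\|h\|_*^2 .
\end{equation}

The off-diagonal entry $j=e^{2w}\delta\chi$ of $k^*$ satisfies $j'=2xj+2z$. It vanishes for large $u$, and also at some point of $[u_c,u_c+1]$, because $\langle h,k_2\rangle=0$. Integrate from that point when $u\le0$, and from $+\infty$ when $u\ge0$. This gives $\|j\|^2\le C\int\cT$. By the gauge condition,
\[
\langle k,\cL_{f\partial_u}g_\tau\rangle=O(L^{-1})\|h\|_{L^2(A)}^2 .
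\]
So \eqref{area} bounds $\|k\|$ by $\|k^*\|$, up to this error. On $A$ the gauge condition controls the derivative of the radial entry of $k$. By \eqref{area}, the derivatives of the other entries are $O(|a|+|b|+|z|+|k|)$. Therefore
\[
\|h\|^2+\|h\|^2_{H^1(A)}\le C\Big(\cP+\int\cT\Big).
\]
Lemma \ref{garding} gives $\|h\|_*^2\le CB(h)+C\ep^{-\gamma}\|h\|^2$. Inserting these two estimates in \eqref{ims} proves the proposition.
\end{proof}

\begin{lemma}\label{neg}
There is a smooth invariant tensor $o$, supported in the solid torus, with
\[
B(o)\le-c,\quad\|o\|\le C,\quad\|o\|_*^2\le C|\log\ep|,\quad\langle o,k_1\rangle\ge c,\quad\langle o,k_2\rangle=0 .
\]
\end{lemma}
\begin{proof}
Take the variation of \eqref{ansatz} with $\delta\chi=0$ and
\[
a=-v'-\tfrac9{32}(v_c'-v_K'),\qquad\delta w=-x-\tfrac9{32}(x_c-x_K),
\]
cut off at $u_1/2$. At the axis $a=\frac74=-\delta w$. So \eqref{ell} is preserved, and $o$ is smooth. Before the cutoff $q=-\sigma'-\frac9{16}(x-x_c)x_c'$, so $\int Yq^2\le C$. The norm bounds follow.

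On $I_2$ the variation is $(\frac1{24},0)-\frac{41}{32}(a_0,b_0)$, up to a negligible error. It contributes $\frac92\cdot24^{-2}Z(-\infty)=\frac1{128}$ to $\int\cQ$ in the limit.

On $I_1$ it tends to the translation $(-v_w',-x_w')$ of the wall. For this variation $\delta\cB=0$, $\delta\cA=-\frac{15}4$ and $\delta p=2p-p'$. Hence
\[
2\int\cQ_w=\int b\,\delta\cA+\big[2a\,\delta p\big]_{-\infty}^{\infty}=\tfrac{25}4-\tfrac{13}2=-\tfrac14 .
\]
Thus $\frac12B(o)\to-\frac{15}{128}$. Finally $\int(-v_w')e^{-u-v_w}=\int e^{-u-v_w}>0$, so $\langle o,k_1\rangle\ge c$ if $U$ is large.
\end{proof}

\section{Lyapunov--Schmidt reduction}
\subsection{A Korn inequality}
For a vector field put $\|X\|_1=\|X/r\|+\|\nabla X\|$. Write $X=X_1+X_2$, where $X_1$ is $1-\vartheta(u+1)$ times the part of $\bar X$ tangent to the orbits.

\begin{lemma}\label{korn}
We have $\|e^{32\bar u/9}X_1\|_1+\|X_2\|_1\le C\|\cL_Xg_\tau\|$.
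\end{lemma}
\begin{proof}
Bochner's formula reads
\[
\int|\nabla X|^2+(\delta X)^2-Ric(X,X)=\tfrac12\int|\cL_Xg|^2 .
\]
Applied with weights, it reduces the claim to its zeroth order part. It also bounds $\psi_2X$, since $Ric<-g$ on its support. With Lemma \ref{poinc} it bounds $\psi_1X^\perp$, after increasing the absolute constant $k_0$ if necessary.

The normal part of $\psi_1\bar X$ is bounded pointwise by the trace of the Lie derivative on the orbits. The tangential frame components $f$ of $\psi_1\bar X/r$ satisfy
\[
f'=(1\pm x-r'/r)f+O(|\cL_{\psi_1\bar X}g_\tau|),
\]
up to a coupling $O(\tau)$ on $[0,1]$. Let $e^{2\Phi}du$ be the projection of $e^{64\bar u/9}\widetilde Wd\mu$. Then $1\pm x-r'/r+\Phi'\ge\gamma$ outside bounded neighborhoods of $u_c$ and $0$. So Hardy's inequality applies. The cutoff errors are $O(L^{-1})\|X\|_{L^2(A)}$, and are absorbed.
\end{proof}

\subsection{The reduced function}
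\begin{proposition}\label{solve}
For $|\tau|\le\tau_0$ there is $h_\tau\in V\oplus\RR o$, of class $C^1$ in $\tau$, such that $\|h_\tau\|_+\le C\ell\ep^{-5\gamma}$ and $DF(g_\tau+h_\tau)$ vanishes on $V\oplus\RR o$. The tensor $h_\tau$ is smooth.
\end{proposition}
\begin{proof}
Subtract from $o$ its $B$-orthogonal projection to $V$. The resulting tensor has $B\le-c$ and norm at most $C\ep^{-\gamma}\|o\|_*$. So $B$ is invertible on $V\oplus\RR o$, with inverse of norm at most $\ep^{-3\gamma}$ for $\|\cdot\|_*$.

By Lemma \ref{korn} and bounded curvature, the operator $X\mapsto\delta(\widetilde W\cL_Xg_\tau)$ from $H^3$ to $H^1$ has an inverse bounded in terms of $\ep$ alone. Let $\Pi$ be the orthogonal projection onto $V$. It follows that $m^{\pm1}\Pi m^{\mp1}-\Pi$ has norm at most $C_\ep\beta$ on $H^2$. Extend $\Pi$ to a projection onto $V\oplus\RR o$ by using $k_1$. For $h$ and $k$ in this space,
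\[
B(h,\Pi(mk))=B(\Pi(mh),k)+O(C_\ep\beta)\|h\|_+\|k\|_* .
\]
Also $\|\Pi(mk)\|_-\le2\|k\|_*$ and $\|\Pi(mh)\|_*\ge\frac12\|h\|_+$. So for small $\beta$ the inverse has norm at most $C\ep^{-3\gamma}$ from the dual of $\|\cdot\|_-$ to $\|\cdot\|_+$.

By Lemma \ref{error} and Proposition \ref{cubic}, the contraction principle applies on a ball of radius $C\tau_0\ep^{-3\gamma}$. The Lipschitz constant is $C\ep^{1/30-8\gamma}$. The implicit function theorem gives the dependence on $\tau$.

Let $S$ represent $DF(g_\tau+h_\tau)$ with respect to $\langle\cdot,\cdot\rangle$. Then
\begin{equation}\label{mult}
S=\Sigma+\lambda_1k_1+\lambda_2k_2,\qquad\Sigma=\cL_Xg_\tau,\qquad\langle S,o\rangle=0 ,
\end{equation}
and $\delta(\widetilde Wh_\tau)$ is smooth. The symbol of $D^2F$ is nonnegative, and its kernel consists of the gauge directions. So this is a Douglis--Nirenberg elliptic system for $(h_\tau,X)$, of Stokes type. It is subcritical: the leading coefficients lie in $H^2\subset C^{1/2}$, and the lower order terms lie in $H^{-7/4}$. The usual bootstrap gives smoothness.
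\end{proof}

\begin{lemma}\label{min}
The function $f(\tau)=F(g_\tau+h_\tau)$ has an interior minimum on $[-\tau_0,\tau_0]$.
\end{lemma}
\begin{proof}
By Proposition \ref{cubic}, $f(\tau)$ differs by $o(\ell^2)$ from the critical value on $V\oplus\RR o$ of
\[
F(g_\tau)+DF(g_\tau)h+\tfrac12B(h).
\]
In particular $f(0)\le F(g_0)+C\ell^2\ep^{-3\gamma}=F(g_0)+o(\tau_0^2)$.

Now let $|\tau|=\tau_0$. The form $B$ is positive on $V$ and negative on its $B$-orthogonal line. So the critical value is at least the minimum over $V$. Let $z_\tau=\frac12e^{2w}\chi'$ be the twist of $g_\tau$, which is supported in $[0,1]$. Then
\begin{align*}
F(g_\tau)&=F(g_0)+\int\cT(z_\tau)+O(\tau^4),\\
DF(g_\tau)h&=2\int\cT(z_\tau,z)+O(\ell)\|h\|_* .
\end{align*}
For $h\in V$ we have $C\ell\|h\|_*\le L^{-1}B(h)+o(\tau_0^2)$. By Proposition \ref{coercive}, the quadratic function is at least
\[
F(g_0)+\int\cT(z+z_\tau)-CL^{-1}\int\cT(z)-o(\tau_0^2).
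\]
The function $\chi+\delta\chi$ equals $\tau$ at a point of $[u_c,u_c+1]$, and vanishes for large $u$. Its derivative is $2e^{-2w}(z+z_\tau)$. By Cauchy--Schwarz and Lemma \ref{inv}, $\int\cT(z+z_\tau)\ge c\tau^2$. Also $\int\cT(z)\le2\int\cT(z+z_\tau)+C\tau^2$. For $L$ large we conclude that $f(\pm\tau_0)\ge F(g_0)+c\tau_0^2$.
\end{proof}

\section{Completion of proofs}
\begin{proof}[Proof of Theorem \ref{fill}]
Take $\tau$ with $f'(\tau)=0$, and put $h=h_\tau$ and $g=g_\tau+h$. We show that the three orthogonal parts of $S$ in \eqref{mult} vanish. By diffeomorphism invariance, for every vector field $X'$,
\begin{equation}\label{bianchi}
\langle\Sigma,\cL_{X'}g_\tau\rangle=-\langle S,\cL_{X'}h\rangle .
\end{equation}
On each ball of radius $r$, apply the Sobolev inequality $H^1\subset L^4$ to $X'$, together with the bounds on $h$ in Proposition \ref{cubic}. This gives
\[
\|\cL_{X'}h\|\le C\ep^{-1/4}\|h\|_+\,\|e^{5\bar u/3}X'\|_1 .
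\]
By Lemma \ref{korn}, $\|\cL_{X_2}h\|\le\ep^{1/4}\|\Sigma\|$ and $\|\cL_{X_1}h\|\le C\ep^{-5\gamma}\|\Sigma\|$.

Use \eqref{bianchi} first with $X'=(1-\vartheta(u))X^\perp$. The cutoff error is $O(\ell)\|\Sigma\|^2$ by Lemma \ref{poinc}. So the norm of $\Sigma^\perp$ over $\{u\le0\}$ is at most $C\ep^{1/8}\|S\|$. Next write $X_1=\sum f^i(u)\partial_i$, with $i\in\{\alpha,y\}$. Then
\[
\cL_{X_1}h=\sum f^i\cL_{\partial_i}h+O(|\cL_{X_1}g_\tau||h|).
\]
The sum has zero average and is supported in $\{u\le0\}$, so it pairs only with $\Sigma^\perp$. Now \eqref{bianchi} with $X'=X$ gives $\|\Sigma\|\le\ep^{1/9}\|S\|$. From $\langle S,o\rangle=0$ and Lemma \ref{neg} we get $|\lambda_1|\le C\|\Sigma\|$. Thus
\[
\|S-\lambda_2k_2\|=o(1)\|S\|.
\]

The tensor $\partial_\tau g_\tau$ has size $e^{2w}$ on $\{u\le0\}$. Its norm is concentrated at the core, and $\|\partial_\tau g_\tau\|\ge c\ep^{\gamma-1/2}$. Hence
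\[
|\langle S,\partial_\tau g_\tau\rangle|\ge c\,\|S\|\,\|\partial_\tau g_\tau\|\ge c\,\ep^{\gamma-1/2}\|S\|.
\]
Write $h=h^V+\lambda o$, where $\|h^V\|+|\lambda|\le C\|h\|_+$. Freeze $X,\lambda_1,\lambda_2$ in \eqref{mult}, and differentiate the identity $\langle S,h^V\rangle=0$ in $\tau$. The derivatives of the metric, of $k_i$ and of $o$ have relative size $O(\ep^{-1/2})$. By Lemma \ref{korn} and invariance, $\|\cL_X\partial_\tau g_\tau\|\le C\ep^{-1/2}\|\Sigma\|$. Since $\langle S,o\rangle=0$, we obtain
\[
|\langle S,\partial_\tau h_\tau\rangle|\le C\ep^{-1/2}\|h\|_+\|S\|\le\|S\|.
\]
So $f'(\tau)=0$ forces $S=0$, and $g$ is critical.

We have $R(g)-R(g_\tau)=o(1)$ in $L^2(d\mu)$, and $P'>0$ on the wall. So $R(g)$ is not constant. Criticality under scaling gives $\int(P^2+\ep|E|^2)dV=9\Vol(g)$, that is, $\cF_t[g]=9\ep^{-1}\Vol(g)^{4/3}$. Since $\sup|h|$ is small, the lower bound follows.
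\end{proof}

\begin{proof}[Proof of Theorem \ref{knots}]
A compact three-manifold with boundary is \emph{excellent} if it is $\mathbb P^2$-irreducible, boundary-irreducible, atoroidal, anannular and not a ball. This property is preserved by gluing along boundary surfaces of genus two. We use the following results, passing to the orientation cover where necessary.
\begin{enumerate}
\item A compact proper $1$-manifold which meets each boundary sphere at least twice, in a compact connected three-manifold with orientable boundary, is homotopic rel boundary to one with excellent exterior \cite{My}.
\item An excellent manifold has a finite-volume hyperbolic structure in which the boundary tori, and a given pants decomposition of the other boundary components, are cusps, and the pants are totally geodesic \cite{Mo}.
\item The discrete faithful representations in $\mathrm{Isom}(\mathbb H^3)$ of the fundamental group of an excellent manifold form a compact set up to conjugacy \cite{Th}.
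\item For $J>1$ and small $\epsilon>0$, Dehn filling along slopes of sufficiently large total normalized length changes the $\epsilon$-thick part by a $J$-bilipschitz map. The threshold does not depend on the manifold \cite[Theorem 1.2]{FPS}. This rests on work of Hodgson--Kerckhoff and Brock--Bromberg.
\end{enumerate}

\emph{A chain of blocks.} Let $H$ be the orientable handlebody of genus two. Remove a ball from $H$, and apply (1) to two arcs parallel into the new boundary sphere. The ball and the neighborhoods of the arcs form a copy of $H$ inside $H$, with excellent complement $D$. In the same way $M$ contains a copy of $H$ with excellent complement $D_M$. Iterating, for every $n$ we have
\[
M=H\cup D\cup\dots\cup D\cup D_M\qquad(n\text{ copies of }D).
\]
Only the last block depends on $M$.

\emph{The knot.} Let $K'\cup O\cup O'$ be the Borromean rings. Deform the hyperbolic structure, keeping $K'$ and $O$ complete, so that the meridian of $O'$ has complex length $\lambda$. Then the cusp of $K'$ has shape $2i\cosh(\lambda/2)$. By analyticity it suffices to check this for cone angles $\theta$, where $\lambda=i\theta$. The cone manifold consists of eight Lambert cubes with two edges shrunk to ideal points. In the upper half-space each cube lies over a rectangle with sides $1$ and $\cos(\theta/2)$, above two hemispheres with these radii centered at opposite corners. The meridian has length $2$ and the longitude $4\cos(\theta/2)$, as claimed.

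For $1/j$ surgery on $O'$ we have $\lambda=2\pi i/(1+2ij)+O(j^{-3})$ by \cite{NZ}. So the shape $\omega_j$ satisfies $\re\omega_j=-\pi^2/(4j^3)+O(j^{-4})$. Fix two large values of $j$ for which the real parts differ by some $\delta_0\in(0,1/(4k_0!))$.

After this surgery, $O$ bounds a disc meeting $K'$ twice, and the punctured disc is totally geodesic \cite{Ad}. Cutting along it gives a ball with two arcs, each returning to the side from which it starts. Use this ball to fill the one removed from $H$, in such a way that the arcs defining $D$ join opposite sides. The four arcs form a knot $K''\subset H$, and $O$ bounds a disc in $H$.

By (2), and since geodesic pants with three cusps are rigid, $M\setminus(K''\cup O)$ is hyperbolic and is obtained by gluing the two pieces isometrically. The cusp torus of $K''$ is a union of four flat annuli, whose twists add modulo $\frac12\ZZ$. So the real part of its shape is $\re\omega_j$ plus a number independent of $j$, modulo $\frac12\ZZ$. For one of our two values of $j$, it has distance at least $\delta_0/2$ from $\frac1{2k_0!}\ZZ$.

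The exterior of $K''\cup O$ in $H$ is excellent, since its double is hyperbolic by the same gluing. By (3), the shapes of both cusps of $M\setminus(K''\cup O)$ lie in a compact set independent of $M$ and $n$. Perform $1/i$ surgery on $O$. This preserves $H$ and $M$, and turns $K''$ into a knot $K$. By (4) we may fix $i$, independently of $M$ and $n$, so that the cusp shape changes by less than $\delta_0/4$. This gives (a). Filling the double shows that, for $i$ large, the exterior $D_0$ of $K$ in $H$ is excellent.

\emph{The injectivity radius.} Now $N$ is the interior of a chain $D_0\cup D_1\cup\dots\cup D_n\cup D_M$ of $\pi_1$-injective blocks. Apply (3) to the union of each two consecutive blocks. We obtain points of $\mathbb H^3$ which fixed generators of the two groups move a bounded distance. Consecutive points are a bounded distance apart, since the groups are nonelementary and range over compact families.

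Triangulate each block in a fixed way, send its vertices to the corresponding point, straighten the simplices, and cone the boundary torus to the cusp. The result is a proper map $\Psi:N\to N$ of degree one modulo two. The image of each block has bounded diameter and carries two noncommuting loops of bounded length. By the Margulis lemma, the injectivity radius is bounded below on this image. The same holds on the part of the cone outside $\cC$. These bounds are universal, except that for the last two blocks they depend on $M$. They do not depend on $n$. Since $\Psi$ is onto, this gives $c_1$.

The surfaces $S_i$ between the blocks carry pairwise nonconjugate subgroups. Only boundedly many elements of $\pi_1N$ move a point of $\partial\cC$ a bounded distance. So, given $d$, only boundedly many of the images $\Psi(S_i)$ come within $d$ of $\cC$. For $n$ large, choose $i<n-1$ such that $\Psi(S_i)$ does not. Restrict $\Psi$ to the side of $S_i$ containing the cusp. Its degree modulo two is locally constant off $\Psi(S_i)$, and equals one far out in the cusp. Hence the $d$-neighborhood of $\cC$ is covered by the cone and the universal blocks. This proves (b). It also shows that $N\setminus\cC$ has unbounded diameter, and therefore unbounded volume, as $n\to\infty$.
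\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $k_0$ from Theorem \ref{fill}, then $c_0$ from Theorem \ref{knots}, and then $t_0$ from Theorem \ref{fill}. These are absolute constants. Given $M$ and $t\ge t_0$, Theorem \ref{knots} provides $c_1$, and Theorem \ref{fill} provides $d$. Now apply Theorem \ref{fill} to a sequence of admissible knots whose volumes tend to infinity. Since $\Vol(\cC)$ is bounded, the critical values tend to infinity.
\end{proof}

\appendix
\section{Proof of Proposition \ref{corestab}}\label{app}
The two components of the variation decouple. We write $x$ for $x_c$.

\subsection*{The first component}
Use the coordinate $\xi$, and put $f_j=-\partial_\xi G_j$. The equation and half the second variation are
\[
\ddot\xi-\dot\xi=-\tfrac12(f_0+\zeta f_1),\qquad\int e^{-s}\big(\dot\psi^2-\tfrac12\partial_\xi(f_0+\zeta f_1)\psi^2\big).
\]
The form is nonnegative by minimality. If it has a kernel, then the kernel contains a function $\psi>0$. Differentiate the equation in $s$ and pair it with $e^{-s}\psi$. This gives $\int f_1\psi\,ds=0$. By Proposition \ref{core}(ii), $f_1$ is positive until $x$ reaches $-5/3$, and negative afterwards.

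Let $x(s_0)=-1$. For $y=-x\in[1,2]$, formula \eqref{force} gives
\[
\partial_\xi f_1=-\frac{15(105y+24y^2-27y^3-10)}{4\kappa^4}<0,\qquad
\partial_\xi f_0\le\frac{24y^2(y^2-1)(y^2+3)}{\kappa^3}\le\frac12 .
\]
So on $[s_0,\infty)$ the function $e^{-s/2}\psi$ is convex. It is square integrable, hence decreasing. Moreover $f_0\le\frac12(\xi-\xi(s_0))$ there. The equation and integration by parts give
\[
\int_{s_0}^\infty f_1e^{s/2}=2\dot\xi(s_0)e^{-s_0/2}+\int_{s_0}^\infty\big(\tfrac12(\xi-\xi(s_0))-f_0\big)e^{-s/2}>0 .
\]
Since $f_1$ changes sign at most once, $\int_{s_0}^\infty f_1\psi>0$. The integral over $(-\infty,s_0]$ is also positive, a contradiction.

\subsection*{The second component}
After one integration by parts the form is $\int e^{-s}(\kappa\dot z^2+V_0z^2)$, where
\[
V_0=3\dot x^2-12\dot x+4x+\frac{16x^2}\kappa-\frac{3(1-x^2)^2(3+x^2)+\frac{15}4(1+3x)\zeta}{\kappa^2}.
\]
For any function $\varphi$ whose jumps are downward, the form is at least
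\[
\int e^{-s}V_\varphi z^2,\qquad V_\varphi=V_0+\varphi-\dot\varphi-\varphi^2/\kappa .
\]
This follows by completing the square for compactly supported $z$. It extends by Fatou's lemma once we know that $V_\varphi>0$. We choose $\varphi$ on three consecutive intervals.

While $x\ge-1$, take $\varphi=-\kappa\dot x/(1-x)>0$. The equation, together with $\dot x<0$ and $\zeta\ge4(1-x)^2$, gives
\[
\kappa^2V_\varphi\ge\tfrac{45}2(1-x)^3+4x\kappa(\kappa+4x)-3(1-x)(1+x)^2(3+x^2).
\]
The last term is at most $9(1+x)$ in size. For $x\ge0$ the right side is therefore at least $\frac{27}2+\frac{47}2x$. For $x=-y\le0$ it is at least $\frac{27}2-\frac{47}2y+30y^2$. Both are positive.

From $x=-1$ until the first zero of $\dot x$, take $\varphi=12(y-1)$, where $y=-x\in[1,2]$. Then
\[
\kappa^2V_\varphi\ge\kappa(8y-12)(3y^2-16y+17)-3(y^2-1)^2(3+y^2)+\tfrac{15}4(3y-1)\zeta .
\]
The first term is at least $-16\kappa\ge-32(1+y)^2$. The second is at least $-21(y-1)(1+y)^2$. Since $\zeta\ge5(1+y)^2$, the sum is positive.

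After the first zero of $\dot x$, if there is one, we have $y>5/3$. Take $\varphi=4y-\kappa\dot x/y$. The jump from $12(y-1)$ to $4y$ is downward, and the equation gives $V_\varphi=15\zeta/(8\kappa y)>0$. \qed

\end{document}
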